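# Eternal solutions of the infinite Atlas model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the solutions of the infinite Atlas model that exist for all times $t\in\mathbb R$, with no assumption of stationarity or finite moments. Each carries a measure $\lambda$ on $(0,\infty)$, its trace, which records the superposition of exponential profiles arriving from infinity. Every extremal solution is a function of the driving noise, and it is determined by its trace and one real number. The masses $\lambda((\varepsilon,2\varepsilon])$ stay bounded as $\varepsilon\to0$. Conversely, every nonzero measure with Gaussian moments for which these masses tend to zero is the trace of exactly one solution. Point masses give the known inhomogeneous stationary profiles, and the gap process has one further extremal solution, the homogeneous equilibrium. For the borderline traces $c\,da/a$ there is a phase transition: as $c$ grows, there is one solution, then a continuum, then none. The first threshold is a fluctuation effect. It comes from a sharp bound valid for every eternal solution: the lowest particle satisfies $\limsup_{t\to-\infty}X_0(t)/\sqrt{|t|}\ge K_*$, where $K_*\approx0.551$ is the largest zero of the parabolic cylinder function $D_{3/2}$.

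## 1. Introduction

Fix $\gamma>0$ and independent standard Brownian motions $W_i$. The infinite Atlas model is the system

$$dY_i(t)=\gamma\,\mathbf 1\{Y_i(t)=\min_jY_j(t)\}\,dt+dW_i(t),\qquad i\in\mathbb N_0. \tag{1.1}$$

We ask which states this system can be in after it has run for an infinite time. In other words, we study its entrance laws from time $-\infty$. Stationary states are the simplest examples, but they turn out to be a one-parameter subfamily of an infinite-dimensional family.

### 1.1. Background

Let $\mathcal U$ be the set of nondecreasing sequences $(x_i)_{i\ge0}$ with $\sum_ie^{-\alpha x_i^2}<\infty$ for all $\alpha>0$. From each point of $\mathcal U$, (1.1) has a unique weak solution. Its order statistics $X_0\le X_1\le\cdots$ form a Markov process in $\mathcal U$ and satisfy

$$dX_i=\gamma\mathbf 1\{i=0\}\,dt+dB_i+\tfrac12(dL_i-dL_{i+1}); \tag{1.2}$$

see [19]. Here the $B_i$ are independent Brownian motions, $L_0\equiv0$, and $L_i$ is the local time at zero of the gap $Z_i=X_i-X_{i-1}$.

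The laws

$$\pi_a=\bigotimes_{i\ge1}\mathrm{Exp}(2\gamma+ia),\qquad a\ge0,$$

are stationary for the gaps. This is due to Pal and Pitman [16] for $a=0$ and to Sarantsev and Tsai [21] for $a>0$. The latter authors conjectured that every stationary gap law is a mixture of the $\pi_a$. Banerjee and Budhiraja [4] proved that each $\pi_a$ is extremal, and [3, 10, 19] give sufficient conditions for convergence to these laws.

For $a>0$, Tsai [23] showed that the positions $X_i(t)+at/2$ themselves have a stationary law $\nu_a$, whose gaps are distributed as $\pi_a$. The law $\nu_a$ is absolutely continuous with respect to the Poisson process of intensity $ae^{ax}dx$. Banerjee, Budhiraja and Rudzis [5] determined the fluctuations around these profiles. They found that the lowest particle is tight in the moving frame, whereas under $\pi_0$ it fluctuates on the scale $t^{1/4}$ [11]. They also pointed to two open directions: the classification of invariant laws, and inhomogeneous profiles out of equilibrium.

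### 1.2. Eternal solutions without drift

Widder [24, 25] proved that the nonnegative solutions of $\partial_tu=\frac12\partial_x^2u$ on $\mathbb R^2$ are exactly the finite functions of the form

$$u(t,x)=\int_{\mathbb R}e^{ax+a^2t/2}\,\mu(da),\qquad\mu\ge0, \tag{1.3}$$

and that $\mu$ is unique. When $\gamma=0$, Poisson processes with these intensities give solutions for all times. They have a lowest particle when $\mu$ is carried by $(0,\infty)$ and $\int a^{-1}\mu(da)<\infty$.

When $\gamma>0$, solutions cannot be superposed. The macroscopic equation is then a Stefan free boundary problem [2, 8, 14].

### 1.3. Our contributions

We prove a counterpart of Widder's theorem for the interacting system. Theorem 2.1 gives a complete set of invariants for extremal eternal solutions, and Theorem 2.2 does the same for the gap process. The Atlas case of the conjecture in [21] follows by restricting to stationary solutions.

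The answer differs from the drift-free picture in two ways. First, the drift allows much heavier measures, including some of infinite mass. Second, at the limit of what is allowed, the measure no longer determines the solution (Theorem 2.4).

The location of this transition depends on the noise. The Stefan problem has a backward self-similar solution with free boundary $K\sqrt{|t|}$ for every $K\ge0$. The particle system realizes values of $K$ arbitrarily close to $K_*\approx0.551$, but no smaller ones (Theorem 2.3).

### 1.4. Proof overview

We work with the convex function

$$V(t,x)=\sum_i(x-X_i(t))_+ .$$

It solves the parabolic obstacle problem $\partial_tV=\frac12\partial_x^2V-\gamma\mathbf 1\{V>0\}$ up to a martingale term. At time $-T$ and at distance of order $\sqrt T$ from the origin, $V$ is at most of order $T$, and the noise is at most of order $T^{3/4}$. After three derivatives in $x$, the drift and the noise are both summable over geometric time scales. Widder's theorem then produces the trace.

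The main step is to show that two solutions with the same trace and the same noise are ordered. We prove that $(V-V')_+(x)\,(V-V')_-(y)$ is a subsolution of the planar heat equation in the mean. Both Itô corrections are harmless: one because particle counts are integers, the other because the particles are coupled by rank. Testing this product against a suitable kernel gives a nonnegative supermartingale that vanishes at time $-\infty$.

The constant $K_*$ arises as follows. A perturbation of $V$ made at time $-T$ is damped by the probability that a Brownian motion avoids the boundary $K\sqrt{|t|}$ for time $T$. This probability is of order $T^{-3/4}$ exactly when $K=K_*$. For smaller $K$, noise from the remote past would have an infinite effect.

Several ingredients come from earlier work.

- Heat kernel test functions for this model appear in [5, 11], and an integrated free boundary problem in [2]. Passing to $V$ is the classical Baiocchi–Duvaut transform, and a related order is used in [9].
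- Our product functional is modeled on two-phase monotonicity formulas [1], with a kernel of Karlin–McGregor type [15].
- The exponents for square root boundaries go back to Breiman [7].
- Sections 3.3 and 3.5 adapt the comparison with finite systems from [10, 19] and the local time argument from [3].

### 1.5. Related Work and Future Research

Ruzmaikina and Aizenman [18] classified the stationary gap laws of independent particles. Entire solutions indexed by measures occur for the Fisher–KPP equation [13]. Eternal solutions of the KPZ fixed point were recently classified in [6, 17], and entrance laws for coalescing and annihilating Brownian motions in [22]. We know of no earlier result of this kind for rank-based diffusions.

Our invariants separate all extremal solutions, but we do not determine their whole range. The remaining cases are traces whose dyadic masses oscillate near zero, and part of the window $c_1\le c\le c_2$ in Theorem 2.4. General rank-dependent drifts also remain open, since Lemma 3.1 uses the particular form of the Atlas drift.

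## 2. Main Results

An *eternal solution* is a $\mathcal U$-valued Markov process $(X(t))_{t\in\mathbb R}$ with the transition function of (1.2). An *eternal gap process* is defined in the same way from the transition function of $Z$. We identify processes that have the same law.

Such a process is *extremal* if its law is not a nontrivial mixture of others. By [12], this holds exactly when its $\sigma$-field at time $-\infty$ is trivial. Moreover, conditioning on that $\sigma$-field writes any eternal process as a mixture of extremal ones.

Let $p_t$ be the $N(0,t)$ density. Let $\mathcal M$ be the set of nonzero measures $\lambda$ on $(0,\infty)$ such that

$$\sup_{0<\varepsilon\le1}\lambda((\varepsilon,2\varepsilon])<\infty,\qquad\int_1^\infty e^{ra^2}\lambda(da)<\infty\quad\text{for all }r>0 .$$

For $\lambda\in\mathcal M\cup\{0\}$ and for a continuous function $v$, put

$$H_\lambda(t,x)=\int a\,e^{ax+a^2t/2}\lambda(da),\qquad \ell(v)=\int_{-\infty}^0\int_{\mathbb R}e^{t-|x|}\arctan v(t,x)\,dx\,dt .$$

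The functional $\ell$ serves only to label ordered families by real numbers.

**Theorem 2.1.**

*(a) For every eternal solution there is a random $\lambda\in\mathcal M$, its trace, such that almost surely*

$$\lim_{s\to-\infty}\sum_ip'_{t-s}(x-X_i(s))=H_\lambda(t,x)\qquad\text{for all }(t,x)\in\mathbb R^2. \tag{2.1}$$

*The trace of an extremal solution is deterministic.*

*(b) If $X$ is extremal, then $X(t)$ is a measurable function of the increments of $B$ before time $t$.*

*(c) Let $X,X'$ be extremal, with the same trace and the same $B$. Then either $V\le V'$ everywhere almost surely, or $V\ge V'$ everywhere almost surely. In particular, an extremal solution is determined by the pair $(\lambda,\mathbf E\ell(V))$.*

*(d) If $\lambda\in\mathcal M$ and $\lambda((\varepsilon,2\varepsilon])\to0$ as $\varepsilon\to0$, then exactly one eternal solution has trace $\lambda$. This covers every finite $\lambda\in\mathcal M$.*

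Translating a solution by $b$ replaces $\lambda(da)$ with $e^{-ab}\lambda(da)$.

**Theorem 2.2.** *The extremal eternal gap processes are the stationary process with law $\pi_0$ and the gap processes of the extremal eternal solutions. Two extremal eternal solutions have the same gap process if and only if one is a translate of the other.*

**Corollary 2.1.** *A law on gaps of configurations in $\mathcal U$ that is preserved by the evolution over some time $\tau>0$ is a mixture of the laws $\pi_a$, $a\ge0$.*

The next result describes how the lowest particle arrives from infinity. Let $K_*$ be the largest zero of $D_{3/2}$.

**Theorem 2.3.** *Every eternal solution satisfies*

$$\limsup_{t\to-\infty}\frac{X_0(t)}{\sqrt{|t|}}\ge K_*\qquad\text{almost surely.}$$

*The constant $K_*$ cannot be increased.*

Finally, put $\mathsf c(K)=2\gamma Kp_1(K)$, with $\mathsf c(\infty)=0$. This function increases on $[0,1]$ and decreases on $[1,\infty]$. Let $c_1=\mathsf c(K_*)$ and $c_2=\mathsf c(1)$, so that $0<c_1<c_2$.

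**Theorem 2.4.** *Let $\lambda\in\mathcal M$ and $c\ge0$. Suppose that $\lambda((\varepsilon,r\varepsilon])\to c\log r$ as $\varepsilon\to0$, for every $r>1$.*

*(a) For every eternal solution with trace $\lambda$, the limit $K=\lim_{t\to-\infty}X_0(t)/\sqrt{|t|}$ exists almost surely. It lies in $[K_*,\infty]$ and solves $\mathsf c(K)=c$. In particular, there is no such solution if $c>c_2$.*

*(b) If $c<c_2$, exactly one eternal solution has trace $\lambda$ and $K>1$. If $c<c_1$, it is the only eternal solution with trace $\lambda$.*

*(c) If $c_1<c<c_2$ and $\lambda(da)=c\,da/a$ near zero, there is also a continuum of extremal solutions with trace $\lambda$ and $K<1$.*

## 3. Proof of Classification Results

Write $P_t$ for the heat semigroup, $\Phi_t$ for the $N(0,t)$ distribution function, and $\Box=\partial_t-\frac12\partial_x^2$. Differential inequalities are meant in the sense of distributions. For $t<0$ put

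$$\xi=x/\sqrt{|t|},\qquad\mathcal E_\kappa(t,x)=e^{\kappa\xi_+^2}.$$

A statement holds *eventually* if, almost surely, it holds for all sufficiently negative $t$. Constants $C$ are deterministic and may change from line to line.

We use the following facts from [19, Section 3] and [20]. With $m$ particles and $L_m\equiv0$, equation (1.2) has a unique solution for every continuous driving path. The solutions $X^{(m)}$ started from the lowest $m$ particles decrease to the infinite system. Thus $X(t)$ is a function of $X(s)$ and the increments of $B$ on $[s,t]$. The following comparisons hold after time $s$.

- **(C1)** If $X(s)\le X'(s)$ and $B'-B$ is nondecreasing, then $X\le X'$.
- **(C2)** If $Z(s)\le Z'(s)$ and $B=B'$, then $Z\le Z'$ and $L-L'$ is nondecreasing.
- **(C3)** $X_i\le X^{(m)}_i$ and $Z_i\le Z^{(m)}_i$ for $i<m$.

The law $\bigotimes_{1\le i<m}\mathrm{Exp}(2\gamma(1-i/m))$ is stationary for $Z^{(m)}$ [16]. Let $\bar{\mathcal U}$ consist of $\mathcal U$ and all finite configurations, with missing particles placed at $+\infty$.

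The gap process determines the local times, hence the increments of $B_i-B_0$. By the law of large numbers it therefore determines the increments of $B$, and so those of $X$. An eternal gap process thus determines positions up to one additive constant. Any choice of this constant, even one that depends on the future, is called a *lift*. For lifts we use conditional probabilities only of translation invariant events.

Itô's formula gives, for $s<t$,

$$V(t)=P_{t-s}V(s)-\gamma\int_s^tP_{t-r}\mathbf 1\{V(r)>0\}\,dr+M_s(t), \tag{3.1}$$

where $M_s(t,x)=-\sum_i\int_s^t\Phi_{t-r}(x-X_i(r))\,dB_i(r)$.

We also need a Gaussian estimate. Suppose $|g(y)|\le e^{\kappa y_+^2/T}$ and $2.2\kappa r\le0.9T$. Since $|p_r^{(j)}|\le Cr^{-j/2}p_{1.1r}$,

$$|\partial_x^jP_rg(x)|\le Cr^{-j/2}\exp\Big(\frac{\kappa x_+^2}{T-2.2\kappa r}\Big),\qquad0\le j\le3. \tag{3.2}$$

Fix a convex $F\in C^2(\mathbb R)$ with bounded $F''$, such that $F=0$ on $(-\infty,0]$ and $0<F'\le1$ on $(0,\infty)$.

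**Lemma 3.1.** *Let $X,X'$ be $\bar{\mathcal U}$-valued solutions driven by the same $B$ in a common filtration. Put $\Delta=V-V'$ and*

$$u_1(t,x)=F(\Delta(t,x)),\qquad u_2(t,x,y)=F(\Delta(t,x))\,F(-\Delta(t,y)).$$

*Let $d\in\{1,2\}$. Let $\Psi(t,\cdot)\ge0$ be smooth on $\mathbb R^d$, with Gaussian decay of $\Psi$ and its derivatives. Then*

$$\langle\Psi,u_d\rangle(t)-\int_s^t\langle\partial_t\Psi+\tfrac12\nabla^2\Psi,\,u_d\rangle\,dr$$

*is a local supermartingale. In particular,*

$$\mathbf E[\Delta_+(t,x)\mid\mathcal F_s]\le P_{t-s}\Delta_+(s)(x). \tag{3.3}$$

*Proof.* Put $\chi_i(x)=\mathbf 1\{X_i<x\}-\mathbf 1\{X'_i<x\}$. Let $\mathsf L^x$ be the total local time of the particles $X_i$ at $x$, minus that of the particles $X_i'$. The terms in $dL_i$ cancel in pairs in Tanaka's formula, so

$$d\Delta(t,x)=-\sum_i\chi_i(x)\,dB_i-\gamma(\mathbf 1\{V>0\}-\mathbf 1\{V'>0\})\,dt+\tfrac12d\mathsf L^x .$$

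Both sequences are ranked, so $\sum_i\chi_i(x)^2=|\Delta_x|$ for almost every $x$. By the occupation times formula, $d\mathsf L^x\,dx=\Delta_{xx}(dx)\,dt$. Hence, after integration against a test function,

$$dF(\Delta)=\tfrac12\partial_x^2F(\Delta)\,dt-A\,dt-F'(\Delta)\sum_i\chi_i\,dB_i,$$

where

$$A=\tfrac12F''(\Delta)\big(\Delta_x^2-|\Delta_x|\big)+\gamma F'(\Delta)\big(\mathbf 1\{V>0\}-\mathbf 1\{V'>0\}\big).$$

The first term of $A$ is nonnegative because $\Delta_x$ is an integer. The second is nonnegative because $\Delta>0$ implies $V>0$. This proves the case $d=1$.

The same identity holds for $F(-\Delta)$ with the two systems exchanged. For $d=2$, the product rule adds the covariation

$$-F'(\Delta(x))\,F'(-\Delta(y))\sum_i\chi_i(x)\chi_i(y)\,dt .$$

This is nonpositive, since $\chi_i(\cdot)$ has the sign of $X_i'-X_i$ wherever it is nonzero.

For (3.3), take $\Psi(r,\cdot)=p_{t+\delta-r}(x-\cdot)$. Then let $\delta\to0$ and let $F$ increase to the positive part. ∎

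By mollification, the lemma also holds for continuous, piecewise smooth $\Psi$ with kinks along finitely many smoothly moving hyperplanes, for as long as $u_d$ vanishes on those hyperplanes.

**Lemma 3.2.** *Let $0<\varepsilon\le0.01$ and $\tau\ge1$, and put $g=P_\tau V(s)$. Given $X(s)$, with probability at least $1-C\tau^{-2}$,*

$$|M_s(t,x)|\le\tau^{3/4+\varepsilon}\big(1+g(x+2\sqrt\tau)/\tau\big)^{1/2+\varepsilon}\quad\text{for all }t\in[s,s+\tau],\ x\in\mathbb R .$$

*The constant $C$ depends only on $\varepsilon$.*

*Proof.* Take $s=0$. For $j\in\mathbb Z$ let

$$Q_j=[0,\tau]\times[(j-1)\sqrt\tau,j\sqrt\tau],\qquad A_j(r)=\sum_i\Phi_{\tau-r}(j\sqrt\tau-X_i(r)).$$

For $(t,x)\in Q_j$ we have $\sum_i\Phi_{t-r}(x-X_i(r))\le2A_j(r)$.

The drift in (1.1) is nonnegative. So $A_j(r)$ is dominated by a sum of independent $[0,1]$-valued variables with total mean $n_j=g'(j\sqrt\tau)$. For integers $p$ this gives $\mathbf EA_j(r)^p\le C(n_j+n_j^p)$.

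Take two points of $Q_j$ with $t\le t'$ and $|x-x'|+\sqrt{t'-t}=d\sqrt\tau$. For $r<t$ their integrands differ by at most $Cd\sqrt{\tau/(t-r)}$, and for $r\ge t$ by at most $1$. The Burkholder–Davis–Gundy and Minkowski inequalities give

$$\mathbf E|M_0(t,x)-M_0(t',x')|^{2p}\le C(d\tau)^p(n_j+n_j^p).$$

For large $p$, Kolmogorov's criterion yields $\mathbf E\sup_{Q_j}|M_0|^{2p}\le C\tau^p(n_j+n_j^p)$.

Put $g_j=g((j+1)\sqrt\tau)/\tau$. By convexity, $n_j\le\sqrt\tau(g_j-g_{j-1})$. Therefore

$$\mathbf P\Big(\sup_{Q_j}|M_0|>\tau^{3/4+\varepsilon}(1+g_j)^{1/2+\varepsilon}\Big)\le C\tau^{-2p\varepsilon}\frac{g_j-g_{j-1}}{(1+g_j)^{1+2p\varepsilon}} .$$

The sum of the fractions over $j$ is at most $\int_0^\infty(1+v)^{-1-2p\varepsilon}dv$. Take $p\ge1/\varepsilon$. ∎

We apply this lemma on the blocks

$$J_n=[-T_n,-T_{n-1}],\qquad T_n=1.01^n,\qquad\tau_n=T_n-T_{n-1}.$$

Let $\mathcal N_n$ be its event for $s=-T_n$ and $\tau=\tau_n$. Suppose that $\alpha\le0.51$ and

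$$P_{\tau_n}V(-T_n)(x)\le CT_n\exp(1.012\,\alpha x_+^2/T_n). \tag{3.4}$$

By (3.2), this holds whenever $V\le C|t|\mathcal E_\alpha$ at time $-T_n$. Then on $\mathcal N_n$,

$$|M_{-T_n}|\le C|t|^{3/4+\varepsilon}\mathcal E_{0.53\alpha}\qquad\text{on }J_n\times\mathbb R. \tag{3.5}$$

**Lemma 3.3.** *Let $w$ and $e$ be continuous on $[s,s']\times\mathbb R$ and bounded in absolute value by $Ce^{Cx^2}$. Suppose that $|M_s|\le e$ and $\Box e\ge0$.*

*(i) If $w\ge0$, $\Box w\ge-\gamma$ and $V(s)\le w(s)$, then $V\le w+2e$. The same holds on a half-line $x\le x_*$ if also $V\le w$ at $x_*$.*

*(ii) If $\Box w\le-\gamma$ on $\{w>0\}$ and $V(s)\ge w(s)$, then $V\ge w-2e$.*

*Proof.* The function $U=V-M_s$ solves $\Box U=-\gamma\mathbf 1\{V>0\}$. Where $U-w-e>0$ we have $V>0$, so $U-w-e$ is subcaloric there. Where $w-U-e>0$ we have $w>0$, so $w-U-e$ is subcaloric there. Apply the maximum principle. ∎

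The classification rests on four propositions, proved in Sections 3.2–3.5. Write

$$\mathcal IH(t,x)=\int_0^{x_+}\tfrac12(x-y)^2H(t,y)\,dy .$$

**Proposition 3.1.** *For every lift of an eternal gap process, (2.1) holds with a random $\lambda\in\mathcal M\cup\{0\}$. Eventually,*

$$V\le C|t|\mathcal E_{0.51},\qquad|V-\mathcal IH_\lambda|\le C|t|\mathcal E_{0.3}. \tag{3.6}$$

*On the event $\{\lambda=0\}$, eventually $V\le C|t|\mathcal E_{0.11}$.*

**Proposition 3.2.** *For every eternal gap process, $Z(t)$ is stochastically dominated by $\pi_0$ for all $t$. In every lift, eventually $X_0(t)\ge-|t|^{0.4}$. For the stationary process with law $\pi_0$, eventually $|X_0(t)|\le|t|^{0.4}$.*

**Proposition 3.3.** *Let $X,X'$ be eternal solutions with the same trace, driven by the same $B$ in a common filtration. Almost surely, either $V\le V'$ everywhere or $V\ge V'$ everywhere.*

**Proposition 3.4.** *An eternal gap process with $\lambda=0$ almost surely is stationary with law $\pi_0$.*

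### 3.1. Proofs of Theorems 2.1 and 2.2

**Proof of Theorem 2.1.** Part (a) follows from Proposition 3.1, except for the claim $\lambda\ne0$. That claim is proved at the end of Section 4 and is not used for (b) or (c). Part (d) is the case $c=0$ of Theorem 2.4(b), proved in Section 5.

Any two eternal solutions can be made conditionally independent given the increments of $B$. The conditional law of a solution up to time $s$ depends only on the increments before $s$. Hence $B$ remains a Brownian motion in the joint filtration. Also, by (3.3), for every $s$,

$$\{V'\le V\text{ everywhere}\}=\{V'(r)\le V(r)\text{ for all }r\le s\}\quad\text{a.s.} \tag{3.7}$$

For (b), let $X'$ be such a copy of an extremal $X$. By (3.7), the variable $U=\mathbf P(V'\le V\mid X)$ is measurable with respect to $(X(r))_{r\le s}$ for every $s$. It is therefore constant.

By Proposition 3.3, $U$ is the conditional distribution function of $\ell(V)$ given $B$, evaluated at $\ell(V)$. A distribution function evaluated at its own variable is constant only if the distribution is a point mass. So $\ell(V)=\ell(V')$, and the ordering forces $X=X'$. This proves (b).

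For (c), part (b) and (3.7) show that $\{V'\le V\}$ is a tail event of the increments of $B$. Its probability is $0$ or $1$, and Proposition 3.3 gives the deterministic order. If in addition $\mathbf E\ell(V)=\mathbf E\ell(V')$, then $X=X'$. ∎

**Proof of Theorem 2.2.** Let $Z$ be an extremal eternal gap process. The event $\{\lambda=0\}$ does not depend on the lift and is measurable at time $-\infty$. If it has probability one, Proposition 3.4 applies.

Otherwise $H_\lambda(0,\cdot)$ increases strictly from $0$ to $\infty$, so exactly one lift has $H_\lambda(0,0)=1$. By (2.1), the function $H_\lambda(0,X_0(s)+\cdot)$ is determined by $(Z(r))_{r\le s}$. This lift is therefore adapted to $Z$, and so it is an extremal eternal solution.

Conversely, the gaps of an extremal solution have a trivial $\sigma$-field at $-\infty$. Its trace is deterministic and nonzero, so the solution is a deterministic translate of the lift just described.

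Finally, every extremal component of the stationary process with law $\pi_0$ is dominated by $\pi_0$, by Proposition 3.2. Their mixture equals $\pi_0$. Almost every component therefore has law $\pi_0$ at all times, and the process is extremal. ∎

### 3.2. Proof of Proposition 3.1

*Step 1: an a priori bound.* Define $x_n$ by $P_{T_n}V(-T_n)(x_n)=2\gamma T_n$, and condition on the configuration at time $-T_n$. In (1.1) the particles receive a total push of $\gamma T_n$ by time $0$. Hence $V(0,x_n)+\gamma T_n$ dominates the corresponding sum for independent Brownian particles.

That sum has mean $2\gamma T_n$. Its variance is at most $CT_n^{3/2}$, because $\operatorname{Var}(b+W(T))_+\le C\sqrt T\,\mathbf E(b+W(T))_+$ for every $b\in\mathbb R$. So

$$\mathbf P(V(0,x_n)\le\gamma T_n/2)\le CT_n^{-1/2}.$$

By the Borel–Cantelli lemma, $V(0,x_n)\to\infty$, and so $x_n\to\infty$. Thus, almost surely, for all large $n$,

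$$P_{T_n}V(-T_n)(0)\le2\gamma T_n. \tag{3.8}$$

We have $p_{\tau_n}(x-y)\le Ce^{x^2/2T_{n-1}}p_{T_n}(y)$, and $V$ is nondecreasing in $x$. So (3.4) holds with $\alpha=1/2$, and (3.5) holds for all large $n$. With (3.1), this gives the first bound in (3.6). It also gives, for $\kappa=0.53\alpha$,

$$R_n(t):=V(t)-P_{t+T_n}V(-T_n),\qquad|R_n|\le C|t|\mathcal E_\kappa\quad\text{on }J_n\times\mathbb R. \tag{3.9}$$

*Step 2: convergence.* The sum in (2.1) equals $H^s(t,x):=\partial_x^3P_{t-s}V(s)(x)$. For $s\in J_n$,

$$H^s-H^{-T_n}=\partial_x^3P_{t-s}R_n(s).$$

By (3.2) and (3.9), this is $O(T_n^{-1/2})$, locally uniformly in $(t,x)$. So $H^s$ converges to a caloric function $H$ on $\mathbb R^2$. Summing the same bounds gives

$$|H-H^{-T_n}|\le CT_n^{-1/2}\mathcal E_\kappa\qquad\text{for }-T_{n-1}\le t<0. \tag{3.10}$$

The same telescoping without derivatives shows that $P_{t+T_n}V(-T_n)(x)=O(T_n)$ for each fixed $(t,x)$.

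*Step 3: positivity.* With $\zeta=(y-x)/\sqrt r$,

$$\partial_x^3p_r(x-y)=r^{-3/2}(\zeta^3-3\zeta)\,p_r(x-y).$$

For $y\ge x$ we have $\zeta^3-3\zeta\ge-2$. For $y<x$ we have $V(s,y)\le V(s,x)\le P_rV(s)(x)$. Hence

$$H^s(t,x)\ge-C(t-s)^{-3/2}P_{t-s}V(s)(x),$$

and so $H\ge0$. By Widder's theorem, $H$ has the form (1.3) for some measure $\mu$.

*Step 4: the representation.* Let $t\in J_{n-1}$ and $g=P_{t+T_n}V(-T_n)$. Since $V$ is convex and nondecreasing, $P_rV(x)$ increases in both $r$ and $x$. So (3.8) gives

$$|g^{(j)}(x)|\le CT_n^{1-j/2}\qquad\text{for }x\le0,\ j\le3. \tag{3.11}$$

With (3.10), it follows that eventually $H(t,x)\le C|t|^{-1/2}$ for $x\le0$. Letting $x\to-\infty$ shows that $\mu((-\infty,0))=0$. Taking $x=0$ shows that $\mu([0,\varepsilon])\le C\varepsilon$ for small $\varepsilon$. Thus $\lambda(da)=a^{-1}\mu(da)$ belongs to $\mathcal M\cup\{0\}$, and $H=H_\lambda$.

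Taylor's formula at $x=0$, with (3.10) and (3.11), gives $|g-\mathcal IH(t)|\le C|t|\mathcal E_{0.6\alpha}$. The difference

$$V(t)-g=R_{n-1}(t)+P_{t+T_{n-1}}R_n(-T_{n-1})$$

obeys the same bound. This proves (3.6).

If $\lambda=0$, then (3.6) gives (3.4) with $\alpha=0.3$. Repeating the argument improves the exponent to $0.18$, and repeating it again gives $0.108$. ∎

### 3.3. Proof of Proposition 3.2

Put $\Sigma_k=\sum_{j\le k}jZ_j$ and $\tilde B_k=kB_k-\sum_{i<k}B_i$. By (1.2),

$$d\Sigma_k=-\gamma\,dt+d\tilde B_k+\tfrac{k+1}2\,dL_k-\tfrac k2\,dL_{k+1}. \tag{3.12}$$

**Lemma 3.4.** *Let $Z^{(m)}$ and $\bar Z$ be $m$-particle gap processes with the same noise, started at time $0$, with $\bar Z$ stationary. Let $T\to\infty$.*

*(i) If $m$ is fixed and $|Z^{(m)}(0)|/T\to0$ in probability, then $(Z^{(m)}(T)-\bar Z(T))_+\to0$ in probability.*

*(ii) If $m\to\infty$, $m/T\to0$ and $Z^{(m)}(0)=0$, then $Z^{(m)}(T)$ converges to $\pi_0$ in finite-dimensional distributions.*

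*Proof.* In (i) we may replace $Z^{(m)}(0)$ with $Z^{(m)}(0)\vee\bar Z(0)$. In both cases the two processes are then ordered. Put $G=|Z^{(m)}-\bar Z|$ and $\Lambda=|L^{(m)}-\bar L|$, coordinatewise. By (C2), $\Lambda$ is nondecreasing and

$$G_j(t)=G_j(0)-\Lambda_j(t)+\tfrac12\big(\Lambda_{j-1}(t)+\Lambda_{j+1}(t)\big),\qquad\Lambda_0=\Lambda_m=0 .$$

Fix $k$. Multiplying by $j\wedge k$ and summing gives $\Lambda_k(\infty)\le2k\sum_jG_j(0)$, which is $o(T)$ in probability.

For $R>0$ we have

$$\Lambda_k(t+R)-\Lambda_k(t)\ge G_k(t)\wedge\big(\bar L_k(t+R)-\bar L_k(t)\big).$$

Indeed, either $G_k$ reaches zero during $[t,t+R]$, or the larger gap stays positive there and gains no local time. By (3.12), the increment of $\bar L_k$ tends to infinity in probability as $R\to\infty$, uniformly in $t$ and $m$. Integrating over $t$ therefore shows that

$$\frac1T\int_0^T\mathbf P(G_k(t)>\delta)\,dt\to0\qquad\text{for every }\delta>0 .$$

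In (i), $\sum_jG_j$ is nonincreasing, and the claim follows. In (ii), $Z^{(m)}(t)$ is stochastically increasing in $t$ by (C2), so $\mathbf EG_k(t)$ is nonincreasing. Since $G_k\le\bar Z_k$ is uniformly integrable, $\mathbf EG_k(T)\to0$. ∎

*Step 1: each gap has zeros in the remote past.* Suppose $Z_k>0$ on $[s,t]$. By (C3) the same holds in every finite approximation. So the lowest $k$ particles and the remaining ones evolve as two separate systems on $[s,t]$.

On this event, $Z_k(t)$ equals $-k^{-1}\sum_{i<k}(B_i(t)-B_i(s))$ plus a function of $Z(s)$, the differences $B_i-B_j$ with $i,j<k$, and $(B_i)_{i\ge k}$. These two terms are independent. Hence

$$\mathbf P\big(Z_k>0\text{ on }[s,t],\ Z_k(t)\le R\big)\le R\sqrt{k/(t-s)} .$$

Let $s\to-\infty$ and then $R\to\infty$.

*Step 2: $\Sigma_k(t)=o(|t|)$ as $t\to-\infty$.* We use induction, starting from $\Sigma_0=0$. Let $\sigma\le t$ be the last zero of $Z_k$. By (3.12),

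$$\Sigma_k(t)\le\Sigma_{k-1}(\sigma)-\gamma(t-\sigma)+\tilde B_k(t)-\tilde B_k(\sigma).$$

For any $\delta\in(0,\gamma)$, the right side is eventually at most $\delta|\sigma|-\gamma(|\sigma|-|t|)\le\delta|t|$.

*Step 3: domination.* Start an $m$-particle system from the lowest particles at time $t-T$. Apply (C3), Step 2 and Lemma 3.4(i) as $T\to\infty$, and then let $m\to\infty$. This shows that $Z(t)$ is dominated by $\pi_0$.

*Step 4: the lowest particle.* At time $-T$, couple $X$ with a system $\bar X$ whose gaps are larger and have law $\pi_0$. By (C2) and (1.2),

$$X_0(0)-X_0(-T)\le\bar X_0(0)-\bar X_0(-T).$$

For $n=\lceil T^{2/3}\rceil$, write

$$\bar X_0=\frac1n\sum_{i<n}\bar X_i-\sum_{j<n}(1-j/n)\bar Z_j .$$

The first term increases by at most $\gamma T/n$ plus a centered Gaussian of variance $T/n$. The second has constant mean, and its fluctuations are $O(\sqrt n)$ in every $L^p$. So the increment of $\bar X_0$ is bounded above by a variable that is $O(T^{1/3})$ in every $L^p$.

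Apply the Borel–Cantelli lemma along the integers, and use $dX_0\le\gamma\,dt+dB_0$ between them. This gives $X_0(t)\ge-|t|^{0.4}$ eventually.

*Step 5: the stationary case.* We need the opposite bound on the increment. Fix an integer $T$ and translate so that $X_0(-T)=0$. The other particles then form a Poisson process of rate $2\gamma$. By Poisson tail bounds, with probability at least $1-CT^{-2}$,

$$V(-T,x)\le\gamma x_+^2+CT^{0.76}e^{0.1x_+^2/T}\qquad\text{for all }x .$$

Apply Lemma 3.2 with $\tau=T$. Then apply Lemma 3.3(i), taking $e$ to be a constant multiple of the heat evolution of the last term, and $w=\gamma x_+^2+e$. With probability at least $1-CT^{-2}$, this gives $V(t,0)\le T^{0.77}$ for all $t\in[-T,0]$.

We now record an estimate that will be used again in Section 5. For a level $x_*$ and an integer $p\ge4$, let $Q=\sum_i(x_*-X_i)_+^p$ and $u=(x_*-X_0)_+$. While $V(t,x_*)\le A$, we have $Q\le Au^{p-1}$, and the drift of $Q$ is at most

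$$\tfrac12p^2Au^{p-3}-\gamma pu^{p-1}\le CA^{(p-1)/2}-\gamma Q/A. \tag{3.13}$$

Here we take $x_*=0$ and $A=T^{0.77}$, and we have $Q(-T)=0$. So

$$\mathbf P(X_0(0)<-T^{0.39})\le CT^{-2}+CT^{1+0.385(p-1)-0.39p},$$

which is summable for large $p$. Conclude as in Step 4. ∎

### 3.4. Proof of Proposition 3.3

Define $(\mathsf S_Tv)(t,x)=T^{-1}v(Tt,\sqrt Tx)$ for $t<0$. Let $\mathcal S$ be the class of continuous functions $w$ on $(-\infty,0)\times\mathbb R$ that are convex in $x$, vanish for $x\le0$, and satisfy, for some $C$,

$$0\le w\le C|t|\mathcal E_{0.51},\qquad-\gamma\le\Box w\le0,\qquad\Box w=-\gamma\text{ on }\{w>0\}.$$

By interior parabolic estimates, these functions are $C^1$ in $x$. For fixed $C$ they form a compact set under locally uniform convergence.

**Lemma 3.5.** *For an eternal solution, almost surely, every sequence $T\to\infty$ has a subsequence along which $\mathsf S_TV$ converges locally uniformly to an element of $\mathcal S$.*

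*Proof.* By (3.6) and convexity, $\mathsf S_TV$ is locally bounded and locally Lipschitz in $x$, uniformly in large $T$. Consider (3.1) on each rescaled block. The rescaled noise tends to zero by (3.5), and the source is bounded. This gives equicontinuity.

Any weak limit of the indicators $\mathbf 1\{\mathsf S_TV>0\}$ takes values in $[0,1]$ and equals $1$ where the limit function is positive. The limit function vanishes for $x\le0$ by Proposition 3.2. ∎

For $z\in\mathbb R^2$ put

$$\Pi(z)=(z_1)_+(z_2)_+\,|z_1^2-z_2^2| .$$

This function is harmonic and homogeneous of degree $4$ in each of the chambers $\{0<z_1<z_2\}$ and $\{0<z_2<z_1\}$.

**Lemma 3.6.** *If $w,w'\in\mathcal S$ and $|w-w'|\le C|t|\mathcal E_{0.3}$, then $w\le w'$ or $w\ge w'$.*

*Proof.* Both $(w-w')_+$ and $(w-w')_-$ are subcaloric. So

$$u(t,z)=(w-w')_+(t,z_1)\,(w-w')_-(t,z_2)$$

is subcaloric in the plane, and it vanishes on the walls of the chambers. The kernel $\Psi_0=|t|^{-5}\Pi(z)e^{-|z|^2/2|t|}$ solves the backward heat equation in the chambers. Hence $\mathcal G_0(t)=\langle\Psi_0,u\rangle$ is nonincreasing, and it is constant only if $u$ is caloric in both chambers.

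The functional $\mathcal G_0$ is bounded, and applying $\mathsf S_T$ to the pair replaces $\mathcal G_0(t)$ with $\mathcal G_0(Tt)$. Take a limit point of $(\mathsf S_Tw,\mathsf S_Tw')$ as $T\to\infty$. Its functional is identically $\mathcal G_0(-\infty)$.

Suppose this number is positive. Then the product $u$ of the limit pair is caloric and nonzero in one chamber. By the strong maximum principle, it is positive throughout that chamber at some time. The positive and negative parts of one function would then both be positive on $(0,\infty)$, which is impossible.

So $\mathcal G_0\equiv0$, and $(w-w')(t,\cdot)$ has one sign for each $t$. One of the two signs occurs along a sequence $t\to-\infty$, and the maximum principle propagates it forward. ∎

We now prove the proposition. The kernel must be modified, because the particles are only known to stay above $b(t)=-2|t|^{0.4}$. For $t\le-1$ put $z=(x-b(t),y-b(t))$ and $r(t)=|t|+|t|^{0.9}$, and define

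$$\Psi(t,x,y)=A(t)\,\Pi(z)\exp\Big(-\frac{|z|^2}{2r(t)}+b'(t)(z_1+z_2)\Big).$$

Inside the chambers, direct computation gives

$$\frac{\partial_t\Psi+\frac12\nabla^2\Psi}{\Psi}=\frac{A'}A-\frac5r+\frac{(1+r')|z|^2}{2r^2}+b''(z_1+z_2)-(b')^2 .$$

We have $1+r'=-0.9|t|^{-0.1}$ and $|b''|\le C|t|^{-1.6}$. Maximizing over $z$ shows that the last three terms sum to at most $C_0|t|^{-1.1}$. Choose $A>0$ with $A'/A=5/r-C_0|t|^{-1.1}$. Then $A\le C|t|^{-5}$, and $\partial_t\Psi+\frac12\nabla^2\Psi\le0$ in the chambers.

Let $\mathcal G(t)=\langle\Psi,u_2\rangle$, with $u_2$ as in Lemma 3.1. The traces agree, so by (3.6) eventually

$$|V-V'|\le C|t|\mathcal E_{0.3}. \tag{3.14}$$

By Lemmas 3.5 and 3.6, every limit point of $(\mathsf S_TV,\mathsf S_TV')$ is an ordered pair. Since $F(v)\le v_+$, rescaling and dominated convergence give $\mathcal G(s)\to0$ almost surely as $s\to-\infty$.

Let $\Omega_t$ be the event that $X_0\wedge X_0'>b$ on $(-\infty,t]$. While $X_0\wedge X_0'>b$, the function $u_2$ vanishes on all the kinks of $\Psi$. So $\mathcal G$, started at time $s$ and stopped when this inequality first fails, is a nonnegative local supermartingale. For $\delta>0$,

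$$\mathbf P\big(\Omega_t\cap\{\mathcal G(t)>\delta\}\big)\le\mathbf E\big[1\wedge\delta^{-1}\mathcal G(s)\big]\longrightarrow0\qquad\text{as }s\to-\infty .$$

Thus $(V-V')(t,\cdot)$ has one sign almost surely on $\Omega_t$. By Proposition 3.2, $\Omega_t$ occurs for all sufficiently negative integers $t$. One of the two signs occurs infinitely often, and (3.3) propagates it forward. ∎

### 3.5. Proof of Proposition 3.4

The hypothesis is invariant under time shifts. By Proposition 3.2 it therefore suffices to show that $Z(0)$ dominates $\pi_0$.

Let $m=\lfloor T^{0.95}\rfloor$, and start $X^{(m)}$ from the lowest $m$ particles at time $-T$. By Proposition 3.1, for large $T$ the number of particles in $(-\infty,x]$ at that time is at most

$$T^{-1/2}V(-T,x+\sqrt T)\le C\sqrt Te^{0.12\xi_+^2}.$$

Hence $X_m(-T)\ge\sqrt{3.7\,T\log T}$. At time $-T$ we also have $0\le V-V^{(m)}\le V\mathbf 1\{x>X_m\}$. So for large $T$,

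$$P_T(V-V^{(m)})(-T)(\sqrt T)\le CT\int_{\sqrt{3.7\log T}}^\infty e^{0.11\xi^2-(\xi-1)^2/2}\,d\xi\le T^{-0.2}.$$

Define $x_T$ by $P_T(V-V^{(m)})(-T)(x_T)=T^{-0.2}$. Then $x_T\to\infty$ almost surely, and (3.3) gives $\mathbf E(V-V^{(m)})(0,x_T)\le T^{-0.2}$. By (C3), for every $i<m$,

$$(V-V^{(m)})(0,x_T)\ge\big(X_i^{(m)}(0)-X_i(0)\big)\wedge\big(x_T-X_i(0)\big).$$

So $X_i^{(m)}(0)-X_i(0)\to0$ in probability for each $i$. By (C2), $Z^{(m)}(0)$ dominates the gaps of an $m$-particle system started with all gaps zero. Lemma 3.4(ii) completes the proof. ∎

### 3.6. Proof of Corollary 2.1

The given law defines an eternal gap process that is invariant under the time shift by $\tau$. On $\{\lambda\ne0\}$, define $y(t)$ by $H_\lambda(t,y(t))=1$. Since $H_\lambda$ is jointly convex and increasing in $x$, the function $y$ is concave.

Its derivative does not depend on the lift. So $(y'(n\tau))_{n\in\mathbb Z}$ is a stationary monotone sequence, and it is therefore constant. Thus $y$ is affine, with some slope $v$, and

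$$\int a\,e^{ay(0)}e^{(av+a^2/2)t}\lambda(da)=1\qquad\text{for all }t .$$

This forces $\lambda$ to be a point mass, located at $a=-2v$.

Next we identify the solution with trace $a\delta_a$. For a Poisson process of intensity $ae^{ax+a^2s/2}dx$, the sum in (2.1) has mean $a^2e^{ax+a^2t/2}$ and variance $O(1/|s|)$. By absolute continuity, the eternal solution built from $\nu_a$ has the same limit in probability. Its trace is therefore $a\delta_a$.

By Theorem 2.1(d), every solution whose trace is a point mass is a translate of one of these solutions. By Theorem 2.2, almost every extremal component of our gap process is then stationary with some law $\pi_a$, $a\ge0$. ∎

## 4. Proof of Lowest Particle Asymptotics

For $\nu\ge1$ let $h_\nu(\xi)=e^{\xi^2/4}D_\nu(\xi)$ be the Hermite function. It satisfies

$$h_\nu''-\xi h_\nu'+\nu h_\nu=0,\qquad h_\nu'=\nu h_{\nu-1},\qquad h_\nu(\xi)\sim\xi^\nu\text{ as }\xi\to\infty .$$

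Its largest zero $\mathsf z(\nu)$ is continuous and strictly increasing in $\nu$, with $\mathsf z(1)=0$, $\mathsf z(3/2)=K_*$ and $\mathsf z(2)=1$. Also $h_\nu'>0$ on $[\mathsf z(\nu),\infty)$. The function

$$\psi_\nu(t,x)=|t|^{-\nu/2}h_\nu(\xi)\,p_{|t|}(x)\,\mathbf 1\{\xi>\mathsf z(\nu)\} \tag{4.1}$$

solves the backward heat equation, except for a convex kink at $\xi=\mathsf z(\nu)$.

**Proof of Theorem 2.3.** We may assume that $X$ is extremal, so that the limsup is a constant. Suppose it is less than $K_*$. Choose $\nu\in(1,3/2)$ such that eventually $X_0(t)<\mathsf z(\nu)\sqrt{|t|}$, and put $\delta=3/4-\nu/2>0$.

*Step 1: a shift of the noise.* Let

$$g_i(t)=|t|^{-3/4-\delta}\,\mathbf 1\{t\le-1,\ i<\sqrt{|t|}\}.$$

Then $\sum_i\int g_i^2\,dt<\infty$. By Theorem 2.1(b), $X=\mathfrak X(B)$ for a nonanticipating functional $\mathfrak X$. Put $X^-=\mathfrak X(B-\int g)$.

By the Cameron–Martin theorem, the laws of $X^-$ and $X$ are equivalent. So $X^-$ solves (1.2) with the shifted noise and has the same trace, and $\Delta=V^--V$ satisfies (3.14).

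If $g$ is replaced with $g\mathbf 1\{t\ge-T\}$, the shifted solution agrees with $X$ until time $-T$, and by (C1) it lies below $X$ afterwards. Cameron–Martin shifts act continuously on measurable functionals, for convergence in probability. Letting $T\to\infty$ gives $X^-\le X$, and so $\Delta\ge0$.

*Step 2: a semimartingale.* Put $Y(t)=\langle\psi_\nu,\Delta\rangle\ge0$ and $\bar\psi(t,x)=\int_x^\infty\psi_\nu(t,y)\,dy$. Apply Itô's formula to both systems with the test function $\int(y-x)_+\psi_\nu(t,y)\,dy$.

The kink contributes a nonnegative multiple of $\Delta$. Eventually the terms in $\gamma$ cancel, because both lowest particles lie in the region where $\bar\psi(t,\cdot)$ is constant. Hence, eventually,

$$dY\ge f(t)\,dt-\sum_i\big(\bar\psi(t,X_i^-)-\bar\psi(t,X_i)\big)\,dB_i,\qquad f(t)=\sum_ig_i(t)\,\bar\psi(t,X_i^-(t)).$$

By Proposition 3.2 and Fubini's theorem, the set of times $t<0$ with $X_{\lfloor\sqrt{|t|}\rfloor}(t)-X_0(t)>\sqrt{|t|}/\gamma$ has finite Lebesgue measure. Outside this set, eventually

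$$f(t)\ge C^{-1}|t|^{-3/4-\delta}\,|t|^{1/2}\,|t|^{-\nu/2}=C^{-1}|t|^{-1}.$$

So $f$ is not integrable at $-\infty$.

Since $X^-\le X$, the quadratic variation of $Y$ grows at a rate of at most

$$C|t|^{-\nu/2}\sum_i\int_{X_i^-}^{X_i}\psi_\nu\,dx=C|t|^{-\nu/2}\langle-\partial_x\psi_\nu,\Delta\rangle\le C|t|^{-(\nu+1)/2}\langle\xi\psi_\nu,\Delta\rangle .$$

Split the last integral at $\xi=\log|t|$, and use (3.14) beyond that point. The rate is then eventually at most $q(t)(1+Y)$, where $q(t)=C|t|^{-(\nu+1)/2}\log|t|$. The function $q$ is integrable at $-\infty$ because $\nu>1$.

*Step 3: the contradiction.* Itô's formula gives, eventually,

$$d\log(1+Y)\ge\Big(\frac f{1+Y}-\frac q2\Big)dt+dN,\qquad d\langle N\rangle\le q\,dt .$$

The quadratic variation of $N$ is finite near $-\infty$, so its increments there are bounded almost surely. Integrate from $s$ to a fixed, sufficiently negative time $t$. It follows that

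$$\log(1+Y(s))+\int_s^t\frac f{1+Y}\,dr$$

stays bounded as $s\to-\infty$. So $Y$ is bounded near $-\infty$, and then $f$ is integrable there. This contradicts Step 2.

Sharpness follows from Theorem 2.4(c) as $c\downarrow c_1$. ∎

This also completes the proof of Theorem 2.1(a). An extremal solution with zero trace would have stationary gaps with law $\pi_0$, by Proposition 3.4. Then $X_0(t)/\sqrt{|t|}\to0$ by Proposition 3.2, contradicting the bound just proved.

## 5. Proof of the Phase Diagram

For $0\le K<\infty$, define $w_K\in\mathcal S$ as follows. It vanishes for $\xi\le K$ and is $C^1$ in $x$. Its second derivative in $x$ tends to $2\gamma$ as $\xi\downarrow K$, and

$$\partial_x^3w_K=2\gamma K|t|^{-1/2}e^{(\xi^2-K^2)/2}\qquad\text{for }\xi>K .$$

Put $w_\infty=0$. These are the only elements of $\mathcal S$ fixed by all $\mathsf S_T$. Indeed, let $|t|f(\xi)\in\mathcal S$ be positive exactly for $\xi>K$. Then $f(K)=f'(K)=0$ and $f''=2\gamma+\xi f'-2f$ on $(K,\infty)$. This gives $f''(K)=2\gamma$, $f'''(K)=2\gamma K$ and $f''''=\xi f'''$.

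Let

$$H^c=c\int_0^\infty e^{ax+a^2t/2}\,da,\qquad G^c=c\int_{-\infty}^0e^{ax+a^2t/2}\,da .$$

Then $H^c+G^c=c\sqrt{2\pi/|t|}\,e^{\xi^2/2}$. This equals $\partial_x^3w_K$ on $\{\xi>K\}$ exactly when $\mathsf c(K)=c$. Under the hypothesis of Theorem 2.4,

$$\sqrt T\,H_\lambda(Tt,\sqrt Tx)\to H^c(t,x)\qquad\text{as }T\to\infty, \tag{5.1}$$

locally uniformly on $\{t<0\}$, together with the derivative in $x$. This holds because the rescaled measures converge vaguely to $c\,da/a$ and have uniformly bounded dyadic masses.

**Lemma 5.1.** *Let $X$ be extremal, with a trace as in Theorem 2.4. Then $\mathsf S_TV\to w_K$ and $X_0(t)/\sqrt{|t|}\to K$ almost surely, for some $K\in[0,\infty]$ with $\mathsf c(K)=c$.*

*Proof. Step 1: convergence of the profile.* By (3.6) and (5.1), every limit point $w$ satisfies $|w-\mathcal IH^c|\le C|t|\mathcal E_{0.3}$. By Lemma 3.6 the limit points are totally ordered, so $\ell$ separates them. The set of limit points is invariant under each $\mathsf S_R$. Comparing growth in $\xi$ shows that it can contain $w_K$ only if $\mathsf c(K)=c$. So it contains at most two self-similar elements.

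Let $j(T)=\ell(\mathsf S_TV)$, and suppose that $\liminf j<v<\limsup j$. Let $w$ be the limit point with $\ell(w)=v$. For small $\delta>0$ there are arbitrarily large $T<T'$ with $j(T)=v$, $j(T')=v-\delta$ and $j\le v$ on $[T,T']$.

Along such $T$ we have $j(RT)\to\ell(\mathsf S_Rw)$, uniformly for $R\in[1,2]$. So $T'/T$ stays away from $1$, and $\ell(\mathsf S_Rw)\le v$ for all $R\ge1$ close to $1$. Upcrossings give the reverse inequality. Hence $\mathsf S_Rw=w$ for these $R$, and then for all $R$.

This would give infinitely many self-similar limit points, one for each $v$. So $j$ converges. The limit point is then unique, and hence self-similar. The value of $K$ is deterministic by extremality.

*Step 2: the lowest particle.* Clearly $\limsup X_0(t)/\sqrt{|t|}\le K$. Let $0<K'<K$, and take a small $\delta>0$ with $K'<K\sqrt{1-3\delta}$. For integers $T$ put $I=[-T,-T+3\delta T]$. Then $\sup_{t\in I}V(t,K'\sqrt T)=o(T)$.

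By Lemma 3.2 and (3.6), $|M_{-T}|\le T^{0.78}$ on $I\times(-\infty,K'\sqrt T]$ for all large $T$. Put $x_*=(K'-\delta)\sqrt T$. Apply Lemma 3.3(i) on the half-line $x\le K'\sqrt T$, with

$$w=\tfrac\gamma2\big(\delta T-(t+T)\big)_++\tfrac\gamma2(x-x_*)_+^2 .$$

It gives $V(t,x_*)\le A:=T^{0.8}$ on the last two thirds of $I$.

Now use (3.13) with $p=60$, killing $Q$ when the bound $V(t,x_*)\le A$ fails. At the start of the second third, $Q\le A^p$. At its end, $\mathbf EQ\le A^pe^{-\gamma\delta T/A}+CA^{(p+1)/2}$. By the maximal inequality, $Q$ exceeds $T^{0.45p}$ during the last third with probability at most

$$CT\,A^{(p-1)/2}\,T^{-0.45p}\le CT^{-2}.$$

So for all large $T$ we have $X_0\ge x_*-T^{0.45}$ on the last third of $I$. Let $\delta\to0$ and $K'\uparrow K$. ∎

The next lemma builds eternal solutions from approximate solutions of the obstacle problem. Fix $\lambda\in\mathcal M$, $K\in(K_*,\infty)$, and a smooth curve $y(t)\sim K\sqrt{|t|}$. Let $G$ be caloric on $\{t<0\}$, with $0\le G\le C|t|^{-1/2}$ for $x\ge y(t)$ and large $|t|$. Put $\hat H=H_\lambda+G$ and

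$$w^*(t,x)=\gamma(x-y(t))_+^2+\int_{y(t)}^{x\vee y(t)}\tfrac12(x-v)^2\hat H(t,v)\,dv .$$

For large $|t|$ this function is convex in $x$ and at most $C|t|\mathcal E_{0.51}$. Integration by parts gives, for $x>y(t)$,

$$\Box w^*=-\gamma-\rho_1(t)(x-y)-\tfrac12\rho_2(t)(x-y)^2, \tag{5.2}$$

where

$$\rho_1=2\gamma y'+\tfrac12\hat H(t,y),\qquad\rho_2=y'\hat H(t,y)+\tfrac12\partial_x\hat H(t,y).$$

**Lemma 5.2.** *Let $\beta\in(3/4,1]$ satisfy $\mathsf z(2\beta)<K$. Suppose that*

$$|t|^{1/2}(\rho_1)_++|t|\,(\rho_2)_+=o(|t|^{\beta-1}). \tag{5.3}$$

*Then for every $\eta>0$ there is an eternal solution with trace $\lambda$ such that, almost surely, $V\le w^*+\eta|t|^\beta\mathcal E_{0.3}$ at $t=-T_n$ for all large $n$. If (5.3) holds with absolute values in place of positive parts, the conclusion holds for $|V-w^*|$.*

*Proof. Step 1: barriers.* Choose $2\beta<\nu'<\nu$ and $K_1$ with $\mathsf z(\nu)<K_1<K$. Let $f$ be smooth, positive and constant near $-\infty$, with $f=h_\nu+\delta e^{0.3\xi^2}$ for $\xi\ge K_1$. Put $\phi=|t|^{\nu'/2}f(\xi)$. For $\xi\ge K_1$,

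$$|t|^{1-\nu'/2}\,\Box\phi=\tfrac12(\nu-\nu')h_\nu+\delta\big(0.12\,\xi^2-0.3-\tfrac12\nu'\big)e^{0.3\xi^2}.$$

For small $\delta$ this is at least $C^{-1}f$. For $\xi\le K_1$ the left side is bounded. Since $f$ is comparable to $\mathcal E_{0.3}$, it suffices to prove the lemma with $f(\xi)$ in place of $\mathcal E_{0.3}$, for small $\eta$.

On $J_n$ let $\phi_n=\eta T_n^{\beta-\nu'/2}\phi$. By (5.2) and (5.3), for large $n$ the function $w^*+\phi_n$ satisfies the differential hypotheses of Lemma 3.3(i). In the two-sided case, $w^*-\phi_n$ satisfies those of Lemma 3.3(ii).

Suppose that the desired bound holds at time $-T_n$ and that $\mathcal N_n$ occurs, where $\varepsilon<\beta-3/4$. By (3.5) we may take

$$e=CT_n^{3/4+\varepsilon}\,(T_n/|t|)^{0.3}\,\mathcal E_{0.3},$$

which is supercaloric. At time $-T_{n-1}$ we have $\phi_n=1.01^{\beta-\nu'/2}\,\eta|t|^\beta f$. This factor is less than one, so the gain absorbs $2e$ when $n$ is large. The desired bound therefore holds at time $-T_{n-1}$.

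*Step 2: approximations.* Start a system $X^N$ at time $-T_N$ from the points $x_i$ defined by $\partial_xw^*(-T_N,x_i)=i+1$. This configuration lies in $\mathcal U$, and $0\le w^*-V\le x_+$ at that time. By Step 1, for large $n\le N$, the desired bounds hold at all the times $-T_N,\dots,-T_n$ with probability at least $1-CT_n^{-2}$. On the same event (3.9) holds on the intervening blocks. So (3.10) holds with $H^{-T_N}$ in place of $H$.

At time $-T_N$,

$$\partial_x^3w^*=2\gamma\delta_y+(H_\lambda+G)\mathbf 1\{x>y\}.$$

Moreover $H_\lambda\le CT_N^{-1/2}$ to the left of $y$, and $G\le CT_N^{-1/2}$ to the right of $y$. It follows that $H^{-T_N}(t,x)\to H_\lambda(t,x)$ as $N\to\infty$.

*Step 3: the limit.* Topologize $\bar{\mathcal U}$ by the distances $P_r|V-V'|(0)$, $r\in\mathbb N$. Sets of the form $\{P_rV(0)\le C_r\text{ for all }r\in\mathbb N\}$ are compact, by convexity and dominated convergence. The transition function is Feller by (3.3).

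For $n'>n$, the barrier at time $-T_{n'}$ bounds $P_{1.1T_{n'}}V(-T_{n'})(0)$ uniformly in $N$. Apply (3.3) with $X'$ empty and $n'$ large. It shows that $P_rV(-T_n)(0)$ is tight in $N$, for each $r$ and $n$.

Along a subsequence, the laws of $X^N(-T_n)$ therefore converge for every $n$. The limits are consistent, and they define a $\bar{\mathcal U}$-valued Markov process indexed by $\mathbb R$. The barrier bounds and (3.10) are closed conditions, so they pass to the limit.

By the Borel–Cantelli lemma, the limit process satisfies the stated bounds, and $H^{-T_n}\to H_\lambda$ on $\{t<0\}$. For a finite system this limit would be zero. So the process takes values in $\mathcal U$, and its trace is $\lambda$. ∎

**Proof of Theorem 2.4.** Part (a) follows by applying Lemma 5.1 and the inequality of Theorem 2.3 to the extremal components.

*Existence in (b).* If $c>0$, let $K>1$ solve $\mathsf c(K)=c$, and take $G=G^c$. If $c=0$, take $K=2$ and $G=0$. In both cases take $y=K\sqrt{|t|}$ and $\beta=1$. Then (5.3) follows from (5.1).

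Let $K_-<1$ be the smaller root of $\mathsf c=c$. If the solution given by Lemma 5.2 had limit $w_{K_-}$ with positive probability, then $w_{K_-}(-1,K)\le\eta e^{0.3K^2}$. This is false for small $\eta$. So its limit corresponds to the larger root.

*Uniqueness in (b).* Take two solutions with trace $\lambda$ and $K>1$, and drive them by the same noise as in Section 3.1. Choose $\nu>2$ with $\mathsf z(\nu)<K$. Eventually both lowest particles lie above $\mathsf z(\nu)\sqrt{|t|}$.

While they do, $\langle\psi_\nu,F(V-V')\rangle$ is a nonnegative local supermartingale, by Lemma 3.1. By (3.14) it is eventually at most $C|t|^{1-\nu/2}$, which tends to zero as $t\to-\infty$. The stopping argument at the end of Section 3.4 gives $V\le V'$. By symmetry, $X=X'$.

If $c<c_1$, then $K_-<K_*$, and part (a) excludes the smaller root.

*Part (c).* Let $K=K_-\in(K_*,1)$, and write $K=\mathsf z(\nu)$ with $\nu\in(3/2,2)$. For $b\in\mathbb R$ put $\theta(t)=b|t|^{\nu/2-1}$ and

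$$y=(K+\theta)\sqrt{|t|},\qquad G=G^c-2\gamma\theta\,|t|^{-1/2}\,\frac{h_\nu'''(\xi)}{h_\nu'(K)} .$$

The function $G$ is caloric. It satisfies the required bounds, because $h_\nu'''=O(\xi^{\nu-3})$ while $\sqrt{|t|}\,G^c$ is of order $1/\xi$. Since $\lambda=c\,da/a$ near zero, $H_\lambda-H^c$ and its derivative in $x$ are exponentially small at $(t,y(t))$.

The Hermite equation gives

$$h_\nu'''(K)=(K^2+1-\nu)\,h_\nu'(K),\qquad h_\nu''''(K)=K(K^2+3-2\nu)\,h_\nu'(K).$$

Put $\tilde K=K+(\nu-1)\theta$. Expanding to first order in $\theta$,

$$\sqrt{|t|}\,y'=-\tfrac12\tilde K,\qquad\sqrt{|t|}\,\hat H(t,y)=2\gamma\tilde K+O(\theta^2),\qquad|t|\,\partial_x\hat H(t,y)=2\gamma\tilde K^2+O(\theta^2),$$

up to exponentially small terms. Hence $|t|^{1/2}|\rho_1|+|t|\,|\rho_2|=O(|t|^{\nu-2})$. The two-sided form of Lemma 5.2 applies with any $\beta$ such that $\max(3/4,\nu-1)<\beta<\nu/2$.

Write $w_b^*$ for the corresponding function $w^*$. For fixed $\xi>K$, a first-order expansion using $h_\nu''(K)=Kh_\nu'(K)$ gives

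$$w_b^*-w_0^*=-2\gamma b\,|t|^{\nu/2}\,\frac{h_\nu(\xi)}{h_\nu'(K)}+O(|t|^{\nu-1}).$$

So the solution obtained from Lemma 5.2 has trace $\lambda$ and limit $w_K$, and almost surely

$$\lim_{n\to\infty}T_n^{-\nu/2}\,(V-w_0^*)(-T_n,\sqrt{T_n})=-2\gamma b\,\frac{h_\nu(1)}{h_\nu'(K)} .$$

Almost every extremal component has the same three properties. Since $h_\nu(1)>0$, different values of $b$ give different extremal solutions. ∎
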